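# The Brauer group of a regular even periodic ring spectrum is its Brauer–Wall group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a weakly even periodic $\mathbb E_\infty$-ring with $\pi_0R$ regular noetherian. We prove that the Brauer group of $R$ is the graded Brauer group of $\pi_*R$. In particular $\mathrm{Br}(KU)=0$, $\mathrm{Br}(KO)\cong\mathbb Z/2$, and every Brauer class of $TMF$ is étale-locally trivial on the moduli stack of elliptic curves. This answers a question of Antieau, Meier and Stojanoska. The theorem holds at all primes and in all dimensions, and it fails without regularity.

## 1. Introduction

Aretz and Stehouwer [AS] show that graded $K$-theory, as a functor, identifies Wall's group of invertible real superalgebras with $\mathrm{Pic}(KO)$, and likewise for $KU$. We determine how far superalgebras also account for invertibility one categorical level higher.

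An *Azumaya algebra* over an $\mathbb E_\infty$-ring $R$ is an $\mathbb E_1$-algebra $A$ that is a compact generator of $\mathrm{Mod}_R$ and for which $A\otimes_RA^{op}\to\mathrm{End}_R(A)$ is an equivalence. The Morita classes of these algebras form the Brauer group $\mathrm{Br}(R)$. Equivalently, $\mathrm{Br}(R)$ is the group of invertible compactly generated $R$-linear stable $\infty$-categories [To, BRS, AG].

### Previous results

- For connective $R$, Toën [To] and Antieau–Gepner [AG] proved that Azumaya algebras are étale-locally trivial, and so computed $\mathrm{Br}(R)$. Their argument needs connectivity.
- Baker–Richter–Szymik [BRS] and Gepner–Lawson [GL] realized graded Azumaya $\pi_*R$-algebras as Azumaya $R$-algebras. Gepner and Lawson also showed that the subgroup of $\mathrm{Br}(KO)$ split by $KU$ is $\mathbb Z/2$.
- Antieau–Meier–Stojanoska [AMS] studied the subgroup $\mathrm{LBr}$ of étale-locally trivial classes. They found $\mathrm{LBr}(KU)=0$ and $\mathrm{LBr}(KO)=\mathbb Z/2$. Up to a finite $2$-group, they computed the subgroup $\mathrm{LBr}(\mathcal M,\mathcal O)\subseteq\mathrm{Br}(TMF)$ of classes that are locally trivial on the moduli stack of elliptic curves. They ask whether this inclusion is an equality. They also ask the analogous question, with a Brauer–Wall enlargement of $\mathrm{LBr}$, for regular even periodic stacks.
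- Hopkins and Lurie [HL] showed that the $K(n)$-local analogue is false. For a Lubin–Tate spectrum with residue field $k$ of odd characteristic, the $K(n)$-local Brauer group is the product of the Brauer–Wall group $\mathrm{BW}(k)$ and an infinite group with filtration quotients $\mathfrak m^j/\mathfrak m^{j+1}$, $j\ge2$.

These results describe subgroups of $\mathrm{Br}(KU)$, $\mathrm{Br}(KO)$ and $\mathrm{Br}(TMF)$. To my knowledge, none of the three full groups was known.

### New results

Call an $\mathbb E_\infty$-ring $R$ *regular periodic* if $\pi_0R$ is regular noetherian, $\pi_{\rm odd}R=0$, and $\omega=\pi_2R$ is an invertible $\pi_0R$-module for which multiplication $\omega\otimes\pi_nR\to\pi_{n+2}R$ is always an isomorphism. Write $\mathrm{Br}^{gr}(\pi_*R)$ for the Brauer group of graded Azumaya algebras, with the Koszul sign rule.

**Theorem A.** *For every regular periodic $R$, the realization map*
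$$\mathrm{Br}^{gr}(\pi_*R)\longrightarrow \mathrm{Br}(R)$$
*is an isomorphism. In particular, if $\pi_2R$ contains a unit, then $\mathrm{Br}(R)\cong \mathrm{BW}(\pi_0R)$.*

If $2$ is invertible and $u\in\pi_2R$ is a unit, the *Clifford algebra* $\mathrm{Cl}_u$ is the Azumaya $R$-algebra with homotopy $\pi_*R[\theta]/(\theta^2-u)$, where $|\theta|=1$. The main step is the following periodic counterpart of Toën's theorem.

**Theorem B.** *Let $A$ be an Azumaya algebra over a regular periodic $R$. Every point of $\operatorname{Spec}\pi_0R$ has an étale neighbourhood over which $A$ is either Morita trivial or Morita equivalent to a Clifford algebra $\mathrm{Cl}_u$. The second case does not occur at points of residue characteristic $2$.*

Theorem B is a local statement, so it applies to every even periodic spectral Deligne–Mumford stack whose underlying stack is regular noetherian. It answers the general question of [AMS].

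**Corollary C.**

1. $\mathrm{Br}(KU)=0$.
2. $\mathrm{Br}(KO)\cong\mathbb Z/2$.
3. $\mathrm{Br}(TMF)=\mathrm{LBr}(\mathcal M,\mathcal O)$. *Hence $\mathrm{Br}(TMF)[\frac12]\cong\mathbb Z/3$, and $\mathrm{Br}(TMF)_{(2)}$ surjects onto $(\mathbb Z/2)^\infty$ with kernel of order at most $8$.*
4. *For a Lubin–Tate spectrum $E$ with residue field $k$, at any prime and height, $\mathrm{Br}(E)\cong\mathrm{BW}(k)$. So no non-algebraic class of Hopkins and Lurie comes from an Azumaya algebra in $\mathrm{Mod}_E$.*

The finite ambiguity in (3) is the one left in the computation of $\mathrm{LBr}$ in [AMS]. We do not resolve it.

### The method

Over a complete local base we try to build a module $P$ with $A\simeq\mathrm{End}(P)$ one cell at a time, in the manner of Toda. We use the synthetic modules of Hopkins–Lurie [HL]; see also [Ps]. The obstruction groups are nonzero, and in the $K(n)$-local setting the obstructions really occur. So the proof must use the fact that $A$ is a generator.

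The new step is to localize synthetic homotopy groups until their coefficient ring becomes a discrete valuation ring (§3). Over that ring a generator is not torsion. A dimension count then produces an idempotent of rank one, and this idempotent kills every obstruction by a parity argument (§4).

Sections 5 and 6 globalize. Section 7 gives a non-regular counterexample and proves an expectation stated in [AS].

## 2. Preliminaries

Until §7, $R$ is regular periodic and $S=\pi_0R$. Modules are left modules. Étale extensions and strict henselizations of $S$ lift canonically to $\mathbb E_\infty$-$R$-algebras [HA, §7.5]. If $S$ is local, the completion $\hat R$ is an $\mathbb E_\infty$-$R$-algebra with homotopy $\hat S\otimes_S\pi_*R$. All these rings are regular periodic.

A *splitting module* for an Azumaya algebra $A$ is an $A$-module $P$, perfect over $R$, such that $A\to\mathrm{End}_R(P)$ is an equivalence. It is automatically a generator, because $A\simeq P\otimes P^\vee$ is one. The class of $A$ is trivial exactly when a splitting module exists, and then the splitting modules form a torsor under the Picard space $\mathbf{Pic}(R)$. A splitting module is compact over $A$. Hence triviality over a strict henselization implies triviality over an étale neighbourhood.

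We use four known facts.

**(F1)** [BRS; GL, §§3.3, 7.1]. Every graded Azumaya $\pi_*R$-algebra is the homotopy of an Azumaya $R$-algebra, unique up to equivalence. The algebras so obtained are the Azumaya algebras with projective homotopy, and are called *algebraic*. This defines the map in Theorem A. A unit in $\pi_2R$ identifies $\mathrm{Br}^{gr}(\pi_*R)$ with $\mathrm{BW}(S)$.

**(F2)** [BR; MS, Theorem 2.4.6]. Every invertible $R$-module is Zariski-locally equivalent to $R$ or $\Sigma R$. So the étale sheaf $\mathbf{Pic}$ has homotopy sheaves $\pi_0=\mathbb Z/2$, $\pi_1=\mathbb G_m$, and $\pi_j=\pi_{j-1}\mathcal O$ for $j\geq2$.

**(F3)** [AMS, §2]. The étale sheaf $B\mathbf{Pic}$ is Postnikov complete, and $\mathrm{LBr}(R)$ is the group of $\mathbf{Pic}$-torsors. There is a natural exact sequence
$$\mathrm{Br}(S)\to\mathrm{LBr}(R)\to H^1_{\text{ét}}(S,\mathbb Z/2),$$
whose first map realizes ungraded Azumaya $S$-algebras.

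**(F4)** [Wa]. Let $k$ be separably closed and $k_*=k[u^{\pm1}]$ with $|u|=2$. Let $D_*$ be a finite-dimensional graded division algebra with graded centre $k_*$. Then either $D_*=k_*$, or $\operatorname{char}k\neq2$ and $D_*\cong k_*[\theta]/(\theta^2-u)$.

Here is a proof of (F4) in all characteristics. The centre of $D_0$ is purely inseparable over $k$. It is therefore fixed by conjugation by odd elements, so it equals $k$. Thus $D_0=k$. A nonzero $\theta\in D_1$ then generates $D_*$, and $\theta^2\in k^\times u$. In characteristic $2$ it would be central. Otherwise it can be rescaled so that $\theta^2=u$.

**The type of an Azumaya algebra.** Relative Hochschild homology $\Theta(A)=A\otimes_{A\otimes A^{op}}A$ is Morita invariant, multiplicative and compatible with base change. It therefore gives a homomorphism $\mathrm{Br}(R)\to\mathrm{Pic}(R)$. Since $\Theta(A^{op})\simeq\Theta(A)$, we have $\Theta(A)^{\otimes2}\simeq R$.

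The parity of $\Theta(A)$ is a locally constant function on $\operatorname{Spec}S$, which we call the *type* of $A$. For algebraic $A$, the module $\pi_*\Theta(A)$ is $\pi_*A$ modulo graded commutators. Trivial algebras have even type. The algebra $\mathrm{Cl}_u$ has odd type, because $[\theta,\theta]=2u$.

## 3. A discrete valuation on synthetic modules

In §§3–4, $S$ is a complete regular local ring of dimension $d\ge1$, with maximal ideal $\mathfrak m=(x_1,\dots,x_d)$ and separably closed residue field $k$. Fix a unit $u\in\pi_2R$ and put
$$K=R/x_1\otimes\cdots\otimes R/x_d,\qquad \pi_*K=k_*=k[u^{\pm1}].$$

By [St, Proposition 3.1], $K$ is a unital associative ring in the homotopy category of $R$-modules. Hence $\mathfrak m\cdot\mathrm{id}_K=0$, and $K\otimes X$ is a sum of shifts of $K$ for every $X$. Also $K^\vee\simeq\Sigma^{-d}K$. By Nakayama's lemma, a perfect $X$ with $K\otimes X=0$ is zero.

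**Lemma 3.1.** *The $k_*$-algebra $\Lambda=\pi_*\mathrm{End}_R(K)$ is exterior on $d$ generators of degree $-1$.*

*Proof.* It has dimension $2^d$. The Bocksteins $R/x_i\to\Sigma R\to\Sigma R/x_i$ give anticommuting elements of square zero. Up to sign, their product is $K\to\Sigma^dR\to\Sigma^dK$. After tensoring with $K$, the first map is split surjective and the second is split injective, so the product is nonzero. Every nonzero graded ideal of an exterior algebra contains the top class. So the map from the exterior algebra to $\Lambda$ is injective, and hence bijective. ∎

### 3.1. Synthetic modules

We recall the construction of [HL] in the generality we need. Let $\mathcal K\subset\mathrm{Perf}(R)$ be the full subcategory of finite sums of shifts of $K$. Let $\mathrm{Syn}$ be the $\infty$-category of additive functors $\mathcal K^{op}\to\mathrm{Sp}$. For an $R$-module $X$, put
$$(\nu X)(Y)=\tau_{\ge0}\,\mathrm{map}_R(Y,X).$$

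Additive spectral presheaves on all of $\mathrm{Perf}(R)$ carry the Day convolution product. Tensoring $F$ with the presheaf represented by $X$ gives $F(X^\vee\otimes-)$. Since $\mathcal K$ is closed under tensoring with perfect modules, the presheaves vanishing on $\mathcal K$ form a localizing tensor ideal. The quotient by this ideal is $\mathrm{Syn}$.

Thus $\mathrm{Syn}$ is presentably symmetric monoidal with unit $\mathbf 1=\nu R$, the functor $\nu$ is symmetric monoidal on $\mathrm{Perf}(R)$, and
$$(\nu X\otimes F)(Y)\simeq F(X^\vee\otimes Y)\qquad(X\text{ perfect}).$$
In particular $\nu X\otimes-$ is exact for the pointwise $t$-structure. This $t$-structure is compatible with the tensor product, since the objects $\nu Y$ with $Y\in\mathcal K$ generate its connective part under colimits.

The heart $\mathcal H$ is the category of graded right $\Lambda$-modules. Put $hX=\pi_0\nu X$; this is the module $\pi_*(K^\vee\otimes X)$. The functor $h$ is homological and preserves filtered colimits.

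Let $\mathbf 1_0=hR=\tau_{\le0}\mathbf 1$, a commutative algebra in $\mathrm{Syn}$. For perfect $X$ we have $hX=\mathbf 1_0\otimes\nu X$, so $h:\mathrm{Perf}(R)\to\mathcal H$ is symmetric monoidal. The $\mathbf 1_0$-modules $hK$ and $h\Sigma K$ are compact generators with discrete mapping spectra. Therefore
$$\mathrm{Mod}_{\mathbf 1_0}(\mathrm{Syn})\simeq D(\mathcal H).$$

Write $\Pi$ for $\nu(\Sigma R)$ and for tensoring with it, so that $\Pi^2\simeq\mathbf 1$. The simple objects of $\mathcal H$ are the invertible objects $\mathbf 1_0$ and $\Pi\mathbf 1_0$. This has three consequences.

- The semisimple objects form a symmetric monoidal subcategory, equivalent to graded $k_*$-modules with the Koszul sign rule.
- Every finite-length object $\sigma\neq0$ is dualizable, and $\sigma\otimes-$ is exact and faithful.
- For such $\sigma$, by Barr–Beck, $N\mapsto\sigma\otimes N$ is an equivalence from $\mathcal H$ to modules in $\mathcal H$ over $\underline{\mathrm{End}}(\sigma)=\sigma\otimes\sigma^\vee$.

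**Lemma 3.2.** *A cofiber sequence $X\to Y\to Z$ of perfect $R$-modules gives a cofiber sequence*
$$\mathrm{cofib}(\nu X\to\nu Y)\longrightarrow\nu Z\longrightarrow\mathrm{coker}(hY\to hZ).$$
*If the first is a sequence of modules over an algebra $A$ in $\mathrm{Perf}(R)$, then the second is a sequence of $\nu A$-modules.*

*Proof.* By the long exact sequence, the first map is an isomorphism on $\pi_i$ for $i\ne0$. On $\pi_0$ it is the inclusion of the image of $hY$ in $hZ$. ∎

### 3.2. The functor $\Phi$

Put $L=\Sigma\Pi^{-1}=\tau_{\ge1}\mathbf 1$. This object is invertible, and the inclusion $\tau:L\to\mathbf 1$ has cofiber $\mathbf 1_0$. Define
$$\pi_{a,b}F=[\Sigma^aL^b,F].$$
The symmetry of $L\otimes L$ is the identity, being a product of two signs. So these groups carry associative products whose Koszul sign depends only on $a$ [Du]. We call $a\bmod 2$ the *parity*.

For $N\in\mathcal H$ we have
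$$\pi_{a,b}N=\mathrm{Ext}_{\mathcal H}^{-a-b}(\Pi^{-b}\mathbf 1_0,N).$$
The Ext algebra of an exterior algebra is polynomial. Lemma 3.1 therefore gives
$$G:=\pi_{*,*}\mathbf 1_0=k[v^{\pm1}][y_1,\dots,y_d],\qquad |v|=(2,-2),\quad|y_i|=(0,-1),$$
where $v$ comes from $u$. This ring is a domain concentrated in even parity.

Let $T=\pi_{*,*}\mathbf 1$. By induction, $\pi_{*,*}(\mathbf 1/\tau^n)$ is even and the transition maps between these groups are surjective. Since $L^n$ is $n$-connective, $\mathbf 1=\lim_n\mathbf 1/\tau^n$. So $T=\lim_n\pi_{*,*}(\mathbf 1/\tau^n)$ is even. The long exact sequences now show that $\tau$ is a nonzerodivisor in $T$, that $T/\tau=G$, and that $\bigcap_n\tau^nT=0$.

Let $W$ be the multiplicative set of homogeneous elements of $T$ with nonzero image in $G$. Every nonzero homogeneous element of $T$ has the form $\tau^nw$ with $w\in W$. Choose a lift $y\in W$ of $y_1$. Then
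$$V'=T[W^{-1}]_{0,0}$$
is a discrete valuation ring with uniformizer $t=\tau y$, and $T[W^{-1}]=V'[v^{\pm1},y^{\pm1}]$. Informally, its valuation is the order of vanishing at $\mathfrak m$.

Let $V$ be the completion of $V'$, and define
$$\Phi_a(F)=V\otimes_{V'}\big(\pi_{*,*}F[W^{-1}]\big)_{a,0}.$$
This is a lax monoidal homological functor from $\mathrm{Syn}$ to graded modules over $V_*=\Phi_*(\mathbf 1)$. The ring $V_*$ is a Laurent ring over $V$ on a generator of degree $2$, and $\kappa_*=V_*/t=\Phi_*(\mathbf 1_0)$ is a graded field. The element $y$ identifies $\Phi_*(L\otimes F)$ with $\Phi_*(F)$. Under this identification $\tau$ induces multiplication by $t$.

**Proposition 3.3.**

(a) *On finite-length objects of $\mathcal H$, $\Phi_*$ is a monoidal functor to finite-dimensional graded $\kappa_*$-modules. It vanishes on the projective ones.*

(b) *Every nonzero map $\Sigma^aL^b\otimes\mathbf 1_0\to\mathbf 1_0$ in $D(\mathcal H)$ induces an isomorphism on $\Phi_*$.*

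(c) *For perfect $X$, the module $\Phi_*(\nu X)$ is finitely generated, and there is a natural exact sequence*
$$0\to\Phi_*(\nu X)/t\to\Phi_*(hX)\to\Phi_{*-1}(\nu X)[t]\to0,$$
*where $[t]$ denotes the kernel of $t$.*

(d) *If $X$ is a perfect generator, then $\Phi_*(\nu X)$ is not a torsion module.*

*Proof.* (a) Finite dimensionality and the Künneth isomorphism hold for simple objects. They pass to extensions by the five lemma, because $\kappa_*$ is a graded field. A finite projective $\Lambda$-module is injective, so its groups $\pi_{*,*}$ lie in $\mathrm{Ext}^0$. They are therefore killed by $y\in W$.

(b) Such a map is a nonzero homogeneous element of $G$, and these have been inverted.

(c), (d) The exact sequence comes from $L\otimes\nu X\to\nu X\to hX$. Consider the class of perfect $X$ for which $\Phi_*(\nu X)$ is finitely generated, and the class for which it is torsion. Both are closed under shifts and retracts. By Lemma 3.2 and (a), both are closed under cofibers. So both are thick. The first contains $R$, so it is all of $\mathrm{Perf}(R)$. The second does not contain $R$, so it contains no generator. ∎

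## 4. The complete local theorem

**Theorem 4.1.** *Let $R$ be as in §3 and let $A$ be an Azumaya $R$-algebra. Then either $A$ is trivial, or $2\in S^\times$ and $A\otimes\mathrm{Cl}_u$ is trivial.*

### 4.1. Splitting the algebra $hA$

**Proposition 4.2.** *After replacing $A$ by $A\otimes\mathrm{Cl}_u$ if necessary, which is needed only when $2\in S^\times$, there is an algebra isomorphism $hA\cong\underline{\mathrm{End}}(\sigma)$ for some finite-length $\sigma\in\mathcal H$.*

*Proof.* By Proposition 3.3(c),(d) and Nakayama's lemma, $\Phi_*(hA)\neq0$. So some composition factor $\sigma$ of the left $hA$-module $hA$ has $\Phi_*(\sigma)\ne0$. Let $C\subseteq\underline{\mathrm{End}}(\sigma)$ be the centralizer of $hA$.

We have $hA\otimes hA^{op}\cong\underline{\mathrm{End}}(hA)$. Hence $N\mapsto hA\otimes N$ is an equivalence from $\mathcal H$ to $hA$-bimodules. Its inverse is its right adjoint, which takes centralizers. So multiplication is an algebra isomorphism
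$$hA\otimes C\cong\underline{\mathrm{End}}(\sigma).\tag{1}$$
By Proposition 3.3(a), $\Phi_*(C)\neq0$.

Let $D$ be the socle of $C$ as an object of $\mathcal H$. It is a subalgebra, corresponding to the graded $k_*$-algebra
$$D_*=\mathrm{Hom}(\Pi^*\mathbf 1_0,C)=\mathrm{Hom}_{hA}(\Pi^*\sigma,\sigma).$$
By Schur's lemma, $D_*$ is a finite-dimensional graded division algebra.

We claim that $C=D$. The ring $\pi_{*,*}D=D_*[y_1,\dots,y_d]$ has no homogeneous zero divisors, so it embeds in its localization at $W$. That localization is finite-dimensional over the bigraded field $G[W^{-1}]$, and hence is a bigraded division ring. It therefore maps injectively to the nonzero ring $\pi_{*,*}C[W^{-1}]$. So $\pi_{*,*}D\to\pi_{*,*}C$ is injective.

Thus $D\to C$ is bijective on $\mathrm{Hom}(\Pi^j\mathbf 1_0,-)$ and injective on $\mathrm{Ext}^1(\Pi^j\mathbf 1_0,-)$, for every $j$. By the long exact sequence, $C/D$ has zero socle. This proves the claim.

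By (1), a graded-central element of $D_j$ gives an $\underline{\mathrm{End}}(\sigma)$-linear map $\Pi^j\sigma\to\sigma$. Such a map comes from a map $\Pi^j\mathbf 1_0\to\mathbf 1_0$. So $D_*$ has graded centre $k_*$. By (F4), either $C=\mathbf 1_0$, or $2\in S^\times$ and $C\cong h\mathrm{Cl}_u$. Now (1) gives the proposition. ∎

From now on we assume $hA=\underline{\mathrm{End}}(\sigma)$. Then $\Phi_*(hA)=\mathrm{End}_{\kappa_*}(\Phi_*\sigma)$.

### 4.2. An idempotent of rank one

**Proposition 4.3.** *There is an idempotent $e\in\Phi_0(\nu A)$ such that $e\,\Phi_*(\sigma)$ is one-dimensional over $\kappa_*$.*

*Proof.* Put $B_*=\Phi_*(\nu A)$. The ring $B_0$ is a finite algebra over the complete ring $V$. So $1$ is a finite sum of orthogonal idempotents $e_i$ with $e_iB_0e_i$ local. By Proposition 3.3(d), at least one of them is not torsion. Call it $e$.

As a graded $V_*$-module, $eB_*e$ is a sum of $a\ge1$ free modules of rank one and $b\ge0$ nonzero cyclic torsion modules. Put $Z=e\Phi_*(\sigma)$ and $n=\dim_{\kappa_*}Z$. Multiplying the sequence of Proposition 3.3(c) by $e$ on both sides gives
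$$0\to eB_*e/t\to\mathrm{End}_{\kappa_*}(Z)\to (eB_{*-1}e)[t]\to0 .$$
Hence $n^2=a+2b$. In particular $n\geq1$, and the unital graded subalgebra $I=eB_*e/t$ of $\mathrm{End}(Z)$ satisfies
$$\dim I=a+b>n^2/2.\tag{2}$$

Let $J$ be the graded Jacobson radical of $I$. The ring $I_0$ is local, so the graded semisimple algebra $I/J$ has no nontrivial idempotent of degree zero. It is therefore a graded division algebra, say of dimension $\delta$.

Every simple graded $I$-module has dimension $\delta$, so $Z$ has a composition series of length $m=n/\delta$. The ideal $J$ acts strictly triangularly with respect to this series. Therefore
$$\dim I\le\delta+\delta^2\,\frac{m(m-1)}2=\frac{n^2}2+\delta\Big(1-\frac n2\Big).$$
Together with (2), this forces $n<2$. ∎

### 4.3. Constructing the splitting module

Replacing $\sigma$ by $\Pi\sigma$ if necessary, we may assume that $e\Phi_*(\sigma)$ lies in even degrees. Then, for $N\in\mathcal H$ of finite length,
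$$e\,\Phi_*(\sigma\otimes N)\cong\Phi_*(N).\tag{3}$$

For an $A$-module $M$ that is perfect over $R$, define $gM\in\mathcal H$ by the isomorphism of $hA$-modules $hM\cong\sigma\otimes gM$. The functor $g$ is homological, and $g\Sigma M\cong\Pi gM$. Proposition 3.3(c), Nakayama's lemma and (3) give
$$e\,\Phi_*(\nu M)=0\iff\Phi_*(gM)=0.\tag{4}$$

Call $Q=A\otimes Y$, with $Y\in\mathcal K$, a *cell*. By the Yoneda lemma,
$$[Q,M]_A=[Y,M]_R=\mathrm{Hom}_{hA}(hQ,hM)=\mathrm{Hom}(gQ,gM).$$
The $hA$-module $hQ=hA\otimes hY$ is projective, and every finite-length $hA$-module is a quotient of one of this form. So $gQ$ is projective, and every finite-length object of $\mathcal H$ is a quotient of some $gQ$. By (4) and Proposition 3.3(a), $e\Phi_*(\nu Q)=0$.

**Proposition 4.4.** *There are $A$-modules $M_0\to M_1\to\cdots$, perfect over $R$, and epimorphisms $p_n:gM_n\to\mathbf 1_0$, such that $gM_n\to gM_{n+1}$ is $p_n$ followed by a section of $p_{n+1}$.*

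*Proof.* We construct $(M_n,p_n)$ inductively so that, with $N_n=\ker p_n$, two conditions hold.

(i) There is an exact sequence $0\to N_n\to F_n\to\cdots\to F_0\to\Pi^n\mathbf 1_0\to0$ in which each $F_i$ is projective of finite length.

(ii) The module $e\Phi_*(\nu M_n)$ is concentrated in odd degrees.

To start, take a cell $M_0$ with an epimorphism $p_0:gM_0\to\mathbf 1_0$.

Given $(M_n,p_n)$, choose a cell $Q$ and a map $Q\to M_n$ such that $gQ\to gM_n$ has image $N_n$. Let $M_{n+1}$ be its cofiber. The long exact sequence for $g$ gives
$$0\to\mathbf 1_0\to gM_{n+1}\to N'\to0,\qquad N'=\Pi\ker(gQ\to N_n),\tag{5}$$
where $\mathbf 1_0$ is the image of $gM_n$. We must show that (5) splits.

Splicing exact sequences shows that $N'$ satisfies (i) with $n+1$ in place of $n$. Consider the resulting connecting map in $D(\mathcal H)$,
$$c:\ \Sigma^{-1}L^{-n-1}\otimes\mathbf 1_0=\Sigma^{-n-2}\Pi^{n+1}\mathbf 1_0\longrightarrow N'.$$
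It is an isomorphism on $\Phi_*$, because $\Phi_*$ kills the projective terms. So $\Phi_*(N')$ is nonzero and concentrated in odd degrees.

Apply $e\Phi_*$ to the cofiber sequence of Lemma 3.2 for $Q\to M_n\to M_{n+1}$. Its third term is $\sigma\otimes N'$. Using (3) and $e\Phi_*(\nu Q)=0$, we obtain a long exact sequence
$$e\Phi_j(\nu M_n)\to e\Phi_j(\nu M_{n+1})\to\Phi_j(N')\to e\Phi_{j-1}(\nu M_n).$$
By (ii), the last map vanishes for parity reasons. So $e\Phi_*(\nu M_{n+1})$ is concentrated in odd degrees, and it is nonzero. By (4),
$$\Phi_*(gM_{n+1})\neq0.\tag{6}$$

Let $w:N'\to\Sigma\mathbf 1_0$ classify the extension (5). By dimension shifting, composition with $c$ is an isomorphism
$$\mathrm{Ext}^1(N',\mathbf 1_0)\cong\mathrm{Ext}^{n+3}(\Pi^{n+1}\mathbf 1_0,\mathbf 1_0).$$
Suppose $w\neq0$. Then $wc\ne0$, so $wc$ is an isomorphism on $\Phi_*$ by Proposition 3.3(b). Hence so is $w$. Its fiber $gM_{n+1}$ then has $\Phi_*=0$, contradicting (6).

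So $w=0$. Let $p_{n+1}$ be a retraction in (5). Its kernel is isomorphic to $N'$, so (i) and (ii) hold for $n+1$. ∎

*Proof of Theorem 4.1.* Let $P$ be the $\mathfrak m$-adic completion of $\operatorname{colim}M_n$. It is an $A$-module. Completion does not change $h$, so Proposition 4.4 gives
$$hP\cong\operatorname{colim}_n\,(\sigma\otimes gM_n)\cong\sigma .$$
In particular $\pi_*(K\otimes P)$ is finite-dimensional over $k_*$.

Put $P_i=P/(x_1,\dots,x_i)$. Each $\pi_jP_i$ is a derived $\mathfrak m$-complete $S$-module, and $(\pi_jP_i)/x_{i+1}$ embeds in $\pi_jP_{i+1}$. By descending induction on $i$ and the derived Nakayama lemma, each $\pi_jP$ is finitely generated. Since $\pi_*R$ has finite graded global dimension, $P$ is perfect.

The maps $M_n\to P$ are $A$-linear, so $hP\cong\sigma$ as $hA$-modules. Therefore $h$ takes $A\to\mathrm{End}_R(P)$ to the isomorphism $hA\to\underline{\mathrm{End}}(\sigma)$. The cofiber of $A\to\mathrm{End}_R(P)$ is perfect and $K$-acyclic, hence zero. So $P$ is a splitting module. ∎

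## 5. Proof of Theorem B

Since $\mathrm{Cl}_u^{op}=\mathrm{Cl}_{-u}$, it suffices to prove the following.

**Proposition 5.1.** *If $S$ is strictly henselian, then either $A$ is trivial, or $2\in S^\times$ and $A\otimes\mathrm{Cl}_u$ is trivial.*

*Proof.* We use induction on $d=\dim S$. If $d=0$, every module is free, so $A$ is algebraic. The graded Wedderburn theorem and (F4) then give the result.

Let $d\ge1$. By Theorem 4.1, after tensoring with $\mathrm{Cl}_u$ if necessary, $\hat R\otimes A$ has a splitting module $\hat P$. In particular $A$ has even type. Let $U$ and $\hat U$ be the punctured spectra of $S$ and $\hat S$, with their sheaves of $\mathbb E_\infty$-rings. By induction, $A$ is étale-locally trivial on $U$. So its splitting modules form a $\mathbf{Pic}$-torsor on $U$.

For $X=U$ or $\hat U$, put
$$\mathfrak p(X)=\lim_n\Gamma(X_{\text{ét}},\tau_{\le n}\mathbf{pic}),$$
where $\mathbf{pic}$ is the sheaf of Picard spectra. By (F3), $\pi_0\mathfrak p(X)$ is the group of invertible sheaves of modules, and $\pi_{-1}\mathfrak p(X)$ is the group of $\mathbf{Pic}$-torsors.

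We claim that the cofiber of $\mathfrak p(U)\to\mathfrak p(\hat U)$ has $\pi_0=0$. We check this on the Postnikov layers listed in (F2).

- *Layer $0$.* The map on $H^0(-,\mathbb Z/2)$ is surjective because $\hat U$ is connected. The map on $H^1(-,\mathbb Z/2)$ is injective. Indeed, for $d\ge2$ its source vanishes by Zariski–Nagata purity. For $d=1$, a henselian discretely valued field has the same absolute Galois group as its completion.
- *Layer $1$.* We have $H^1(\hat U,\mathbb G_m)=0$ because $\hat S$ is factorial. The map $H^2(U,\mathbb G_m)\to H^2(\hat U,\mathbb G_m)$ is injective for every henselian regular local ring [Če, Proposition 3.3].
- *Layers $j\ge2$.* Each sheaf is zero or the ordinary structure sheaf. The rings $S$ and $\hat S$ have the same local cohomology at $\mathfrak m$. So the cofiber of the $j$th layer is zero or $\Sigma^j(\hat S/S)$. Together, and in the limit, these layers contribute a $2$-connective spectrum.

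This proves the claim. Hence $\mathfrak p(U)\to\mathfrak p(\hat U)$ is injective on $\pi_{-1}$ and surjective on $\pi_0$.

By injectivity, $A|_U$ has a splitting module $P_U$. Its pullback to $\hat U$ differs from $\hat P|_{\hat U}$ by an invertible module. By surjectivity, we can twist $P_U$ so that the two are equivalent as $A$-modules. Form the $A$-module
$$P=\hat P\times_{\Gamma(\hat U,\hat P)}\Gamma(U,P_U).$$

Then $P|_U\simeq P_U$, and $P\to\hat P$ is an equivalence after tensoring with the Koszul module $R/(x_1,\dots,x_d)$. So $\hat R\otimes P\to\hat P$ is an equivalence both over $U$ and after tensoring with the Koszul module. It is therefore an equivalence.

By faithful flatness, $\pi_*P$ is finitely generated, so $P$ is perfect. By faithful flatness again, $A\to\mathrm{End}_R(P)$ is an equivalence. ∎

## 6. Proofs of Theorem A and Corollary C

**Lemma 6.1.** *If $P$ is a splitting module for an algebraic Azumaya algebra $A$, then $\pi_*P$ is projective over $\pi_*R$.*

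*Proof.* We may assume that $S$ is strictly henselian. Since $A$ has even type, (F4) shows that $\pi_*A\otimes_Sk$ is a graded matrix algebra over $k_*$. Lift an idempotent of rank one to an idempotent $f\in\pi_0A$.

The corresponding summand $fP$ has $\mathrm{End}_R(fP)\simeq R$. So it is invertible, and by (F2) it is a shift of $R$. Thus $\mathrm{Hom}_R(fP,P)$ is both a shift of $P$ and a summand of $A$. ∎

*Proof of Theorem A.* We may assume that $\operatorname{Spec}S$ is connected.

If an algebraic $A$ has a splitting module $P$, then Lemma 6.1 gives $\pi_*A=\mathrm{End}(\pi_*P)$ with $\pi_*P$ a graded projective generator. This proves injectivity.

For surjectivity, first suppose that $A$ has odd type. By Theorem B, $2\in S^\times$. The line bundle $N=\pi_1\Theta(A)$ satisfies $N^{\otimes2}\cong\omega$. This isomorphism makes $\pi_*R\oplus(\pi_*R\otimes_SN)$, with $N$ in degree $1$, into a graded algebra that is locally a Clifford algebra. It is graded Azumaya of odd type. After tensoring $A$ with its realization, we may assume that $A$ has even type.

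By Theorem B, the class of $A$ now lies in $\mathrm{LBr}(R)$. Its image in $H^1_{\text{ét}}(S,\mathbb Z/2)$ dies on a finite étale double cover $R\to R'$. By (F3), $A'=R'\otimes A$ has a compact generator $M$ such that $\mathrm{End}_{A'}(M)$ is algebraic.

Regard $M$ as an $A$-module. It is compact because $R'$ is perfect over $R$. It is a generator because $A$ is a summand of $A'$. Étale-locally, $R'=R\times R$ and $\mathrm{Mod}_A\simeq\mathrm{Mod}_R$. There $M$ corresponds to a sum $P_1\oplus P_2$ with each $\mathrm{End}_R(P_i)$ algebraic. By Lemma 6.1, each $P_i$ has projective homotopy.

So $\mathrm{End}_A(M)$ has finitely generated projective homotopy étale-locally, and therefore globally. Thus $A$ is Morita equivalent to the algebraic Azumaya algebra $\mathrm{End}_A(M)^{op}$. ∎

*Proof of Corollary C.*

(1) We have $\mathrm{BW}(\mathbb Z)=0$ [GL, Example 7.7].

(2) By (1), every class in $\mathrm{Br}(KO)$ is split by $KU$. The group of such classes is $\mathbb Z/2$ [GL, §7].

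(3) The type of an Azumaya $TMF$-algebra is a locally constant function on $\mathcal M$. This stack is regular and connected, and has points of characteristic $2$. By Theorem B the type is even and the algebra is étale-locally trivial. The remaining statements are the computation of $\mathrm{LBr}(\mathcal M,\mathcal O)$ in [AMS].

(4) The ring $\pi_0E$ is complete regular local, and $\mathrm{BW}(\pi_0E)\cong\mathrm{BW}(k)$ [GL, Example 7.8]. ∎

## 7. Two complements

### 7.1. Regularity cannot be dropped

**Proposition 7.1.** *The conclusions of Theorems A and B fail for the commutative dg algebra $R=\mathbb C[\epsilon]/(\epsilon^2)[u^{\pm1}]$, with $|\epsilon|=0$, $|u|=2$ and zero differential.*

*Proof.* Let $X=Re_0\oplus Re_1$ with $|e_i|=i$. Give it the differential $\epsilon x$, where $xe_1=e_0$ and $xe_0=u^{-1}e_1$. This dg module is acyclic. Let $A$ be its strict endomorphism dg algebra.

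The differential of $A$ is $\epsilon[x,-]$, and $[x,-]^2=0$. So $A$ is an extension of two finite free modules with zero differential, and is perfect. Derived reduction modulo $\epsilon$ is conservative, and it takes $A$ to a graded matrix algebra. Hence $A$ is Azumaya and is not Morita equivalent to a Clifford algebra. Since $\pi_0R$ is strictly henselian, it remains to show that $A$ is not trivial.

Suppose $P$ is a splitting module, chosen semifree over $A$. Strict Morita theory gives $P=X\otimes_RN$, for a dg module $N$ that is free as a graded module. The homology of $N/\epsilon$ is one-dimensional over $\mathbb C[u^{\pm1}]$.

The boundary map of $0\to N/\epsilon\to N\to N/\epsilon\to0$ vanishes by parity. So a generator of this homology lifts to a cycle of $N$. The resulting map $\Sigma^iX\to P$ of graded-free modules is a quasi-isomorphism modulo $\epsilon$, and hence a quasi-isomorphism. Then $P$ is acyclic, a contradiction. ∎

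### 7.2. Invertible Banach superalgebras

Let $\mathcal B_{\mathbb F}$, for $\mathbb F=\mathbb R$ or $\mathbb C$, be the Morita $\infty$-category of graded Banach algebras defined in [AS]. In its homotopy category, a map $A\to B$ is a homotopy class of graded $(B,A)$-bimodules that are finitely generated projective over $B$. Aretz and Stehouwer compute the invertible objects that are finite-dimensional and semisimple, and expect that there are no others up to equivalence [AS, §3.4]. This is correct.

**Proposition 7.2.** *Every invertible object of $\mathcal B_{\mathbb F}$ is equivalent to a finite-dimensional graded division algebra.*

*Proof.* An equivalence $A\hat\otimes B\to\mathbb F$ is given by a finite-dimensional graded module $X$. Scaling the off-diagonal blocks of a composition series to zero gives a homotopy from $X$ to its semisimplification. So we may assume that $X$ is semisimple.

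Let $A'$ be the quotient of $A$ that acts faithfully on $X$. Its graded radical carries each simple summand of $X$ into a proper submodule, so the radical is zero. Thus $A'$ is Morita equivalent to a finite product of graded division algebras $D_i$.

The equivalence factors through $A'\hat\otimes B$, and $B$ is invertible. So $A$ is a retract of $A'$ in the homotopy category. Hence $\mathrm{id}_A=\bigoplus_i r_is_i$ for some maps $s_i:A\to D_i$ and $r_i:D_i\to A$.

Since $A$ is invertible, its monoid of endomorphisms under $\oplus$ is that of $\mathbb F$, namely $\mathbb N^2$. The identity corresponds to $(1,0)$. So $r_is_i=\mathrm{id}_A$ for some $i$.

The nonzero $D_i$-bimodule $s_ir_i$ is idempotent up to homotopy. Dimension is a homotopy invariant, so this bimodule has rank one on each side and is invertible. An invertible idempotent is the identity. Hence $A\simeq D_i$. ∎

The Brauer space $\mathbf{Br}(KU)$ is connected by Corollary C. Combining this with Proposition 7.2 and the comparison theorem of [AS, §3.4] gives
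$$\tau_{\le4}\,\mathbf{Br}(KU)\simeq B\,\mathbf{Pic}(\mathcal B_{\mathbb C}).$$
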